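\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb,overcite,theorem}
\theorembodyfont{\upshape}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\D{{\cal D}}
\def\JV{I_{JV}}
\def\Ent{\mathrm{Ent}}
\def\Var{\mathrm{Var}}
\def\Cov{\mathrm{Cov}}
\def\eps{\varepsilon}
\def\pf{\noindent{\bf Proof:} }
\begin{document}

\begin{center}
{\bf \Large On the Jensen--Varadhan Functional for Asymmetric Simple Exclusion in Dimension $d\ge 2$.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4mm}
\begin{quote}\small
ABSTRACT: For finite range exclusion in dimension $d\ge2$ with a drift of rational direction, we prove that the Jensen--Varadhan functional is the exact exponential cost of every weak solution of the hydrodynamic equation. We also prove that neither this functional nor its lower semicontinuous envelope is the large deviation rate function.
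\end{quote}

\section{Introduction}

Under Euler scaling the density of an asymmetric simple exclusion process (ASEP) converges to the entropy solution of Burgers' equation \cite{R}. Large deviations from this limit have been studied for the one-dimensional, totally asymmetric, nearest neighbour model. Jensen \cite{J} and Varadhan \cite{V} showed that they take place on weak solutions and proved an upper bound. Lower bounds were obtained at special solutions \cite{J,V,Vi}, and Quastel and Tsai \cite{QT} derived a full large deviation principle from a determinantal formula. As noted in ref.~\citen{SV}, these results do not cover partial asymmetry. There are analogues for viscous and stochastic conservation laws \cite{BBMN,Ma}, and a study of several space dimensions in the regime where the deviations concentrate on weak solutions \cite{BBC}.

The cost proposed by Jensen and Varadhan is infinite unless the density is a weak solution of
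\begin{equation}
\partial_t\rho+\partial_1F(\rho)=0,\qquad F(r)=r(1-r).
\label{burgers}
\end{equation}
In that case it is the mass of the positive part of the entropy production
\begin{equation}
\mu_\rho=\partial_ts(\rho)+\partial_1q(\rho),
\label{mu}
\end{equation}
where $s(r)=r\log r+(1-r)\log(1-r)$ and $q(r)=F(r)s'(r)-r$, so that $q'=F's'$.

Does the same functional govern ASEP in dimension $d\ge2$, at speed $N^d$? Neither bound appears to be known for the particle system. In this article we show that the functional gives the exact cost of every weak solution, however irregular, and that the answer is nevertheless negative. Layers parallel to the drift, of width $\sqrt N$, produce deviations that no limit of weak solutions achieves at a comparable price. We do not identify the cost of evolutions that are not weak solutions.

The lower bound rests on the observation by which Loulakis \cite{L} proved the symmetry of the diffusion coefficient: reflecting space turns the generator into its adjoint. Applied to whole trajectories, it turns a shock, which costs nothing, into an anti-shock whose cost is exactly the entropy it creates. This replaces exact formulae. Time reversal as a source of optimal fluctuation paths is familiar from macroscopic fluctuation theory \cite{BDGJL}, and backward solutions also appear in ref.~\citen{QT}.

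\section{Notation and Results}

Let $d\ge2$ and let $p:\Z^d\to[0,\infty)$ have a finite support that generates $\Z^d$, with $p(0)=0$. We assume that the drift is a non-zero multiple of an integer vector. After an automorphism of $\Z^d$ and a change of the time unit we may then suppose that
\[
\sum_z z\,p(z)=e_1 .
\]
Put $\T=\R^d/\Z^d$ and $\T_N=\Z^d/N\Z^d$, and write points as $x=(x_1,y)$. The process $\xi_t$ on $\{0,1\}^{\T_N}$ has generator $NL$, where
\[
Lf(\xi)=\sum_{x,x'}p(x'-x)\,\xi(x)(1-\xi(x'))\,\big(f(\xi^{x,x'})-f(\xi)\big)
\]
and $\xi^{x,x'}$ is $\xi$ with the values at $x$ and $x'$ exchanged. We construct it from independent Poisson clocks $\omega_{x,x'}$ of rates $Np(x'-x)$, whose joint law is $P$. When $\omega_{x,x'}$ rings, a particle at $x$ moves to $x'$ if that site is vacant. Under common clocks the order between two configurations is preserved, and the number of sites where they differ never increases.

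For $g:\T\to[0,1]$ let $g^N(x)$ be its average over the cube of side $1/N$ centred at $x/N$, and let $\nu_g$ be the product measure with means $g^N$. Fix $\rho_*\in(0,1)$. Then $\PP=\nu_{\rho_*}\otimes P$ is the law of the stationary process.

The empirical density and current act on functions $G$ on $[0,T]\times\T$ by
\[
\pi^N(G)=\int_0^T\!N^{-d}\sum_xG(t,\tfrac xN)\xi_t(x)\,dt,\qquad
J^N(G)=N^{-d-1}\!\!\sum_{\text{jumps}}\!z_1\,G(t,\tfrac xN).
\]
The last sum runs over the jumps $x\to x+z$ performed at times $t\le T$. We denote by $\|\cdot\|$ the norm of the dual of $C^1([0,T]\times\T)$.

A {\em weak solution} is a measurable $\rho:[0,T]\times\T\to[0,1]$ that satisfies (\ref{burgers}) in the sense of distributions. It is weakly continuous in time, so it has an initial value $\rho_0$. Set
\[
\JV(\rho)=\sup\{\mu_\rho(\varphi):\ \varphi\in C_c^\infty((0,T)\times\T),\ 0\le\varphi\le1\},
\]
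\[
I_0(\rho_0)=\int\Big(\rho_0\log\frac{\rho_0}{\rho_*}+(1-\rho_0)\log\frac{1-\rho_0}{1-\rho_*}\Big)dx .
\]
On pairs (density, current) define $I(\rho,F(\rho))=I_0(\rho_0)+\JV(\rho)$ if $\rho$ is a weak solution, and $I=\infty$ otherwise. Our results are the following two theorems.

\begin{theorem}\label{exact}
Let $\rho$ be any weak solution and $A_\delta=\{\|\pi^N-\rho\|+\|J^N-F(\rho)\|<\delta\}$. Then
\[
\lim_{\delta\to0}\liminf_{N\to\infty}\frac{\log\PP(A_\delta)}{N^d}
=\lim_{\delta\to0}\limsup_{N\to\infty}\frac{\log\PP(A_\delta)}{N^d}=-I_0(\rho_0)-\JV(\rho).
\]
\end{theorem}

\begin{theorem}\label{fails}
For every $K$ and all sufficiently large $T$ there are a smooth function $G=G(t)$ and a constant $c_0>0$ such that
\[
\liminf_{N\to\infty}N^{-d}\log\PP\big(J^N(G)\ge2c_0\big)\ge\log\min(\rho_*,1-\rho_*),
\]
whereas $\JV(\rho)\ge K$ for every weak solution with $\iint GF(\rho)>c_0$. Hence, for large $T$, the large deviation upper bound for $(\pi^N,J^N)$ fails both with $I$ and with its lower semicontinuous envelope.
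\end{theorem}

\section{Some Properties of Weak Solutions}

Let $\rho$ be a weak solution. For almost every $y$ the slice $\rho^y=\rho(\cdot,\cdot,y)$ is a weak solution on the circle with initial value $\rho_0(\cdot,y)$, and
\begin{equation}
\int\JV(\rho^y)\,dy\le\JV(\rho).
\label{slice}
\end{equation}
To see this, choose for each $y$, measurably, the best of finitely many test functions of $(t,x_1)$, and mollify in $y$.

We therefore study one space variable $x$, and write $z=(t,x)$. Call a Lipschitz function $u$ a {\em solution} if $u_x\in[0,1]$ and $u_t=-F(u_x)$ almost everywhere, and put $\mu_u=\mu_{u_x}$. A weak solution on the circle is the $x$-derivative of a solution on $[0,T]\times\R$, its {\em height}. If $\JV$ is finite, then $\mu_u$ is a Radon measure on $(0,T)\times\R$ and $\mu_u^+$ has mass $\JV$ per period. The {\em rotation} $-u(-z)$ of a solution is again a solution, with entropy production $-\mu_u(-\cdot)$.

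A jump from $\alpha$ on the left to $\beta$ on the right has speed $v=1-\alpha-\beta$, and the current across it is $j=F(\alpha)-v\alpha=\alpha\beta$. If $\alpha>\beta$ we call it an {\em anti-shock}. It produces entropy at the rate
\begin{equation}
c(\alpha,\beta)=\int_\beta^\alpha\frac{(\alpha-r)(r-\beta)}{r(1-r)}\,dr\le(\alpha-\beta)^2 .
\label{c}
\end{equation}
If $\alpha<\beta$ it is a {\em shock}, and the rate is $-c(\beta,\alpha)$.

Let $\Lambda(v)=\min_{0\le r\le1}(vr-F(r))$. This is a concave $C^1$ function, equal to $-(1-v)^2/4$ on $[-1,1]$. If $u$ is Lipschitz with $u_x\in[0,1]$ and $u_t\ge-F(u_x)$, mollification gives
\begin{equation}
u(t+h,x+vh)-u(t,x)\ge h\Lambda(v)\qquad(h>0).
\label{super}
\end{equation}
A segment with $|v|\le1$ for which equality holds is {\em calibrated}.

For a probability measure $\nu$ on $[0,1]$ set $\Gamma(\nu)=\Cov_\nu(F,s)-\Cov_\nu(r,q)$. Since $F''=-2$ and $s''\ge4$,
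\begin{multline*}
(F(a)-F(b))(s(a)-s(b))-(a-b)(q(a)-q(b))\\
=-\tfrac12\iint_{[a,b]^2}(F'(r)-F'(r'))(s'(r)-s'(r'))\,dr\,dr'\ge\tfrac23(a-b)^4 .
\end{multline*}
Integrating against $\nu\otimes\nu$ we get
\begin{equation}
\Gamma(\nu)\ge\Var(\nu)^2 .
\label{gamma}
\end{equation}
The first lemma combines arguments of Tartar \cite{T} and of De Lellis, Otto and Westdickenberg \cite{DOW} (see also ref.~\citen{P}). We include the proof because $s'$ is unbounded.

\begin{lemma}\label{rigid}
Let $u_n$ be solutions in an open set $\Omega$ that converge locally uniformly to $u$, with $\mu_{u_n}^+(\Omega)\to0$. Then $\partial_xu_n\to u_x$ in $L^1_{loc}$, $u$ is a solution, and
\begin{equation}
u(t,x)=\max_{|v|\le1}\{u(t-h,x-vh)+h\Lambda(v)\}
\label{HL}
\end{equation}
whenever the triangle swept by these segments lies in $\Omega$.
\end{lemma}
\pf The $\mu_{u_n}$ are bounded as distributions and have bounded positive parts, so their total variations are locally bounded. Thus $\mu_{u_n}(\varphi\,(u_n-u))\to0$ for $\varphi\in C_c^\infty(\Omega)$. If $\nu_z$ is a Young measure of $\partial_xu_n$, this says that $\int\varphi\,\Gamma(\nu_z)\,dz=0$. By (\ref{gamma}) the $\nu_z$ are point masses. The convergence is therefore strong, $u$ is a solution, and $\mu_u\le0$.

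Let $\zeta$ be smooth and suppose that $u-\zeta$ has a strict local maximum, equal to $0$, at $z$. Put $\psi=(u-\zeta+\delta)^+$ near $z$, and let $\nu$ be the distribution of $u_x$ on $\{\psi>0\}$. As $\int\nabla\psi=0$, the means of $r$ and of $F$ under $\nu$ tend to $\zeta_x(z)$ and $-\zeta_t(z)$ when $\delta\to0$. The inequality $\mu_u(\psi)\le0$ then reads $\Gamma(\nu)\le o(1)$. So $\Var(\nu)\to0$ and $\zeta_t+F(\zeta_x)=0$ at $z$. In particular $u$ is a viscosity subsolution.

Since $|F'|\le1$ on $[0,1]$, the comparison principle in cones of slope one \cite{CL} bounds $u$ from above by the Hopf--Lax solution with the same values on the base of the triangle. This is one inequality in (\ref{HL}), and (\ref{super}) is the other.\qquad$\Box$

For a solution $u$ let $E_h(z)$ be the left side of (\ref{HL}) minus the right side. We have $0\le E_h\le Ch$. By scaling, compactness and Lemma~\ref{rigid}, for each $\eps>0$ there is $C_\eps$ such that
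\begin{equation}
E_h(z)\le\eps h+C_\eps\,\mu_u^+\big(z+(-2h,2h)^2\big)
\label{excess}
\end{equation}
whenever this square lies in the domain of $u$.

Next we construct backward characteristics. For solutions all of whose entropy productions are measures, generalized characteristics are studied in ref.~\citen{CLM}.

\begin{lemma}\label{curve}
Let $u$ be the height of a weak solution on the circle with $\JV<\infty$. Every point of $(0,T)\times\R$ is the upper end of the graph of a $1$-Lipschitz function $\gamma$, starting at time $0$, with the following properties. There are measurable $1\ge\alpha(t)\ge\beta(t)\ge0$ such that, almost everywhere,
\[
v:=\gamma'=1-\alpha-\beta,\qquad j:=-\tfrac{d}{dt}u(t,\gamma(t))=\alpha\beta ,
\]
and the restriction of $\mu_u^+$ to the graph dominates $c(\alpha,\beta)\,dt$.
\end{lemma}
\pf Go down from the given point in steps of duration $h$, each time along a maximizer in (\ref{HL}). Let $\gamma$ be a uniform limit of these paths as $h\to0$. Let $m(t)$ be the density of the absolutely continuous part of $\mu^+_u$ on its graph. Sum (\ref{excess}) over the steps in a time interval, use the concavity of $\Lambda$, and differentiate. With (\ref{super}) this gives, for every $\eps$,
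\[
0\le-j-\Lambda(v)\le\eps+C'_\eps\,m\qquad\text{a.e.}
\]
Where $m=0$ we may therefore take $\alpha=\beta=(1-v)/2$.

Consider now a time at which $m>0$. By the differentiation theorems for measures, at almost every such time:
\begin{itemize}
\item[(a)] $\gamma$ and $u(\cdot,\gamma(\cdot))$ are differentiable;
\item[(b)] on the graph, $\mu_u^+$ has density $m$ and $\mu_u^-$ has density $0$;
\item[(c)] off the graph, $|\mu_u|$ has mass $o(h)$ in the ball of radius $h$ about $z=(t,\gamma(t))$.
\end{itemize}
Let $\bar u$ be a limit point of $h^{-1}(u(z+h\,\cdot)-u(z))$. Then $\bar u(t',vt')=-jt'$. In each open half-plane bounded by this line, Lemma~\ref{rigid} applies to the rescaled functions and to their rotations. Hence $\bar u$ is a solution, and $\mu_{\bar u}$ is the measure $m\,dt'$ on the line. Also, each point of a half-plane is both the upper end and the lower end of calibrated segments, of locally uniform duration.

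Two such segments have the same speed, since otherwise their chord would violate (\ref{super}) by strict concavity. So each point $z'=(t',x')$ of the half-plane has a unique speed $V(z')$. This speed is continuous in $z'$, and the line through $z'$ remains calibrated until it meets the boundary.

If $V(z')\ne v$ the line does meet the boundary, and by rotation we may assume that this happens at a time $t_0<t'$. By (\ref{super}) the function
\[
\sigma\mapsto-j\sigma+(t'-\sigma)\,\Lambda\Big(\frac{x'-v\sigma}{t'-\sigma}\Big)
\]
is maximal at $t_0$. Differentiating gives $F(r)-vr=j$ for $r=(1-V(z'))/2$. Thus $V$ takes at most three values, so it is constant. Then $V\bar u_x-F(\bar u_x)=\Lambda(V)$ shows that $\bar u_x$ is constant in the half-plane.

We conclude that $\bar u_x$ is a single jump, with entropy production $m>0$. It is therefore an anti-shock, and $m=c(\alpha,\beta)$.\qquad$\Box$

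Divide the torus of the variable $y$ into equal cubes $B$, and call the sets $\{y\in B\}$ {\em lanes}. A weak solution is {\em polygonal} if, in each lane of such a division, it is independent of $y$ and is constant on each of finitely many polygons in $(t,x_1)$. Its discontinuities within a lane are called {\em fronts}.

The next proof uses maxima of elementary solutions, as in ref.~\citen{QT}, and a finite grid of densities, as in ref.~\citen{D}. Our forest of curves resembles the planted networks of ref.~\citen{DDV}.

\begin{lemma}\label{dense}
If $\JV(\rho)<\infty$ there are polygonal solutions $w_n$ such that
\[
\|w_n-\rho\|+\|F(w_n)-F(\rho)\|\to0,\qquad w_n(0)\to\rho_0\ \text{ in }L^1,
\]
and $\limsup\JV(w_n)\le\JV(\rho)$.
\end{lemma}
\pf In each lane replace $\rho$ by its slice at a uniformly chosen point of $B$. As the lanes shrink, this approximates $\rho$, $\rho_0$ and $y\mapsto\JV(\rho^y)$ in $L^1$, on average over the choices. By (\ref{slice}) it is then enough to work on the circle. There it suffices to approximate the height $u$ uniformly, with the stated control of the initial slope and of $\JV$. We may assume that the total mass lies in $(0,1)$.

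Take a finite $\delta$-net of the open cylinder and attach to each of its points a curve from Lemma~\ref{curve}. Follow each curve downwards until it first meets an earlier one. This yields a finite forest rooted at time $0$, whose arcs satisfy $\sum\int c(\alpha,\beta)\,dt\le\JV$.

Subdivide the arcs finely, including all net points and junctions among the vertices, and replace them by their chords. For a chord $e$ from $z$ to $z'$, of duration $\tau_e$ and speed $v$, put $j=(u(z)-u(z'))/\tau_e$. The inequalities $j\ge0$ and $j+v\ge0$ are inherited from the arc, and $j\le(1-v)^2/4$ by (\ref{super}). So $r^2-(1-v)r+j$ has roots $\alpha_e\ge\beta_e$ in $[0,1]$. By bounded convergence, a fine enough subdivision has
\[
\sum_e\tau_e\,c(\alpha_e,\beta_e)\le\JV+\delta .
\]
Add horizontal edges that finely partition the circle at time $0$, with the roots of the forest among their vertices. All edges are taken shorter than $\delta$. Let $\hat u_0$ be the linear interpolation of $u(0,\cdot)$ along the horizontal edges.

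Choose a finite grid of $[0,1]$, of mesh $\theta$, that contains $0$, $1$, all $\alpha_e,\beta_e$ and the slopes of $\hat u_0$. For an edge $e$ from $z=(t_z,x_z)$ to $z'$, and $t\ge t_z$, define
\[
A_r^z(t,x)=u(z)+r(x-x_z)-F(r)(t-t_z),\qquad U_e=\min_{r\in\text{grid}}\max(A_r^z,A_r^{z'}).
\]
Let $\hat u(t,\cdot)$ be the maximum of $U_e(t,\cdot)$ over the edges that have started by time $t$ and over their integer translates. This maximum is locally finite.

For a chord, $A_r^{z'}-A_r^z=\tau_e(\alpha_e-r)(r-\beta_e)$, which is non-positive at $r=0,1$. Hence $U_e(t_z,x)\le u(z)+\min(0,x-x_z)$. Moreover $U_e(z')\ge u(z')$. It follows that a chord starts below the function attached to the chord preceding it, or below $\hat u_0$. The horizontal edges give $\hat u(0,\cdot)=\hat u_0$. Thus $\hat u$ is continuous. It is pieced together from the affine solutions $A_r^z$, so $\hat u_x$ is polygonal.

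We have $\hat u\ge u$ on the net. By (\ref{super}), $\min_{0\le r\le1}A_r^z\le u$ after time $t_z$, so $\hat u\le u+C\delta+T\theta^2$ everywhere. Both functions are Lipschitz, so they are uniformly close.

It remains to count anti-shocks. The slopes of $U_e(t,\cdot)$ are the grid points on the lower convex envelope of $r\mapsto\max(A_r^z,A_r^{z'})(t,0)$. For $t>t_z$ this function is strictly convex, unless $e$ is a chord and $t\le t_{z'}$. In that case it is concave on $[\beta_e,\alpha_e]$ and agrees with its convex envelope elsewhere. So the jumps of $\partial_xU_e$ join consecutive grid points, except for the jump $(\alpha_e,\beta_e)$, which lasts for time $\tau_e$. A downward jump in the slope of a maximum is contained in a downward jump of an active term. By (\ref{c}),
\[
\JV(\hat u_x)\le\sum_e\tau_e\,c(\alpha_e,\beta_e)+T\theta\cdot\#\{\text{edges}\}.
\]
Let $\theta\to0$ and then $\delta\to0$.\qquad$\Box$

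\section{Some Properties of Controlled Processes}

A {\em control} is a joint law $Q$ of finitely many families of clocks and of a random element $Z$. The element $Z$ is known at time $0$ and includes the initial configurations of all processes under consideration. The {\em cost} is the mean relative entropy, with respect to the Poisson law, of the clocks given $Z$. Forgetting part of $Z$ can only reduce the cost. The costs of disjoint sets of clocks add up to at most the total. A sequence of controls is {\em cheap} if its cost is $O(N^d)$. Clocks are {\em typical} if they have law $P$ and are independent of everything else. Expectations $E$ refer to $Q$.

Under a control of finite cost the clocks have predictable intensities $Nb_{x,x'}(t)$, and the cost equals $NE\int\sum\Psi(b_{x,x'}\,|\,p(x'-x))\,dt$, where $\Psi(b|p)=b\log(b/p)-b+p$. Note that
\begin{equation}
b\theta\le\Psi(b|p)+p(e^\theta-1).
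\label{young}
\end{equation}
For uniformly bounded predictable $g_{x,x'}$ put $X=\sum\int g_{x,x'}(d\omega_{x,x'}-Np(x'-x)dt)$. Under the Poisson law $\exp(\pm N^{-1/2}X)$ has mean at most $e^{CN^d}$. By the entropy inequality, for cheap controls,
\begin{equation}
N^{-d-1}E|X|\to0 .
\label{mart}
\end{equation}

Put $V_0=2\sum|z|p(z)$, so that $V_0\ge2$.

\begin{lemma}\label{local}
Under a cheap control, let $\xi,\xi'$ use the same clocks within an open box or ball $U\subset\T$. If initially they differ at $o(N^d)$ sites of $U$ in expectation, and $t_N\to t$, then the same is true at time $t_N$ in $\{x:\mathrm{dist}(x,U^c)>V_0t\}$.
\end{lemma}
\pf Let $G(t,x)=\psi(D(x)-V_0t)$. Here $D$ is a smooth $1$-Lipschitz approximation of $\mathrm{dist}(\cdot,U^c)$, and $\psi$ is smooth, non-decreasing and zero up to a small positive value, so that $G$ is supported in $U$. A common ring either does nothing to the discrepancies, or removes two of them, or moves one between the ends of the pair. By (\ref{mart}) and the choice of $V_0$, the expectation of $N^{-d}\sum G(t,x/N)|\xi_t(x)-\xi'_t(x)|$ increases by at most $o(1)$.\qquad$\Box$

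For a law $f$ on configurations put
\[
\Ent(f)=\sum_\xi f(\xi)\log f(\xi),\qquad
\D(f)=\sum_{|x-x'|=1}\sum_\xi\Big(\sqrt{f(\xi^{x,x'})}-\sqrt{f(\xi)}\Big)^2 .
\]
Divide $\T_N$ into blocks with sides $\ell$ or $\ell+1$. Let $C_\ell$ bound the logarithmic Sobolev constants of nearest neighbour exchanges in a block, over all particle numbers. We fix $\ell=\ell_N\to\infty$ with $\ell\le\log N$ and $C_\ell\ell^d\le N^{1/4}$. Let $\xi^\ell(x)$ be the density in the block of $x$. For a box $\Pi\subset\T$ set
\[
\Delta_\Pi(\xi,g)=N^{-d}\sum_{x/N\in\Pi}|\xi^\ell(x)-g^N(x)|,\qquad\Delta=\Delta_\T .
\]
Write $f_t$ for the law of $\xi_t$, and call $t$ {\em regular} if $\D(f_t)\le N^{d-1/2}$.

We shall use Marton's inequality \cite{M}. If $\nu$ is a product of $n$ probability measures, then $f$ and $\nu$ can be coupled so that on average at most $(nH(f|\nu)/2)^{1/2}$ coordinates differ, where $H$ is relative entropy. The following lemma collects standard consequences of the entropy method \cite{KL,K}.

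\begin{lemma}\label{regular}
We have $N\int_0^T\D(f_t)\,dt\le C(N^d+\text{cost})$, with $C$ depending only on $p$. So under a cheap control the irregular times have measure $o(1)$. Uniformly over regular times and boxes $\Pi$:
\begin{itemize}
\item[(i)] the marginal of $f_t$ on $\Pi$ has $\Ent=E\sum_{x/N\in\Pi}s(\xi_t^\ell(x))+o(N^d)$;
\item[(ii)] for a fixed profile $g$, $\xi_t$ can be coupled with a sample of $\nu_g$ so that they differ on average at no more than $N^d(E\Delta_\Pi(\xi_t,g)+o(1))$ sites of $\Pi$;
\item[(iii)] the spatial average of a local function against a continuous weight may be replaced, with error $o(1)$ in $L^1$, by that of its Bernoulli mean at density $\xi_t^\ell(x)$.
\end{itemize}
\end{lemma}
\pf By mixing $Q$ with $\PP$ we may assume $f_t>0$. With $W=f_t(\xi^{x,x'})/f_t(\xi)$,
\begin{equation}
\frac d{dt}\Ent(f_t)=N\,E\sum_{x,x'}b_{x,x'}\,\xi(x)(1-\xi(x'))\log W .
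\label{dent}
\end{equation}
Apply (\ref{young}) with $\theta=\frac12\log W$, and use $2(\sqrt W-1)=W-1-(\sqrt W-1)^2$. The terms $W-1$ cancel because the uniform measure is invariant. The squares give the Dirichlet form of $L$. That form dominates a multiple of $\D$, since a nearest neighbour exchange is a bounded product of exchanges along the support of $p$. As $-N^d\log2\le\Ent\le0$, the first claim follows.

Let $\hat f$ be obtained from $f_t$ by a uniform random permutation within each block. Given the block sums it is a product measure, so $H(f_t|\hat f)\le C_\ell\D(f_t)$. We have $\Ent(f_t)=\Ent(\hat f)+H(f_t|\hat f)$, and Stirling's formula gives (i) for the whole torus. The same argument applies to marginals, whose Dirichlet forms are smaller.

By Marton's inequality $f_t$ and $\hat f$ can be coupled with equal block sums and $o(N^d)$ discrepancies. This gives (iii), by the equivalence of ensembles. Finally, $\nu_g$ is within $o(N^d)$ discrepancies of a product measure with constant density in each block. Two laws that are invariant under permutations within blocks can be coupled so that the number of discrepancies in each block is the difference of the block sums. This gives (ii).\qquad$\Box$

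By (\ref{mart}) and (iii), for cheap controls and smooth $G$,
\begin{equation}
E\|J^N-F(\xi^\ell)\|\to0,
\label{current}
\end{equation}
\begin{equation}
N^{-d}\sum_xG\,\xi_t(x)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}N^{-d}\sum_x\big(\partial_tG\,\xi_t(x)+\partial_1G\,F(\xi^\ell_t(x))\big)dt+o(1),
\label{mass}
\end{equation}
with the error in (\ref{mass}) tending to $0$ in $L^1$. The convergence in (\ref{current}) holds in norm because the unit ball of $C^1$ is precompact in $C^0$ and the total variation of $J^N$ has bounded mean.

We need only two elementary cases of the hydrodynamic limit. Put $\tau_0=1/(20V_0)$.

\begin{lemma}\label{two}
Let the clocks be typical and let $\xi_0$ have law $\nu_g$, where $g$ takes two values $\beta<\alpha$. Let $t_N\to t\le\tau_0$.
\begin{itemize}
\item[(i)] If $g$ depends only on $y$, then $E\Delta(\xi_{t_N},g)\to0$.
\item[(ii)] Let $g=\beta$ for $-\frac12<x_1<0$ and $g=\alpha$ for $0<x_1<\frac12$, and put $v=1-\alpha-\beta$. Then $E\Delta_\Pi(\xi_{t_N},g(\cdot-vte_1))\to0$ for $\Pi=\{|x_1|\le\frac14\}$, and
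\[
\liminf N^{-d}\,\Ent(f_{t_N})\ge\int s(g)-t\,c(\alpha,\beta).
\]
\end{itemize}
\end{lemma}
\pf The process stays between two stationary ones, of densities $\beta$ and $\alpha$. So $E\Delta$ tends to $0$ on any box where the mean density tends weakly to $\beta$ or to $\alpha$. Let $m$ and $j$ be weak limit points of $E\xi_t$ and $EF(\xi_t^\ell)$. By (\ref{mass}), the convergence to $m$ is uniform in time and $\partial_tm+\partial_1j=0$. In case (i), $m$ does not depend on $x_1$, so $m=g$.

In case (ii), $m$ and $j$ do not depend on $y$. By Lemma~\ref{local}, $m=g$ and $j=F(g)$ where $V_0t<|x_1|<\frac12-V_0t$. By concavity, $e=j-F(\beta)-v(m-\beta)$ is non-negative. It vanishes in the region just described, and
\[
(\partial_t+v\partial_1)m+\partial_1e=0 .
\]
Take $\psi\ge0$ supported in $[-\frac13,0]$ and non-increasing on $[-\frac14,0]$. Then
\[
\frac d{dt}\int\psi(x_1-vt)(m-\beta)=\int\psi'(x_1-vt)\,e\le0,
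\]
so $m=\beta$ to the left of $vt$ in $\Pi$. In the same way $m=\alpha$ to the right.

On $[\frac14,\frac34]$ let $r(t,\cdot)$ be the rarefaction fan issued from the downward jump at $\frac12$. Since $j\le F(m)$, the height of $m$ satisfies (\ref{super}). It therefore lies above the height of $r$, with equality at both ends of the interval. As $r$ is non-increasing, the Hardy--Littlewood--P\'olya majorization inequality gives $\int s(m)\ge\int s(r)$ on that interval. The shock and the fan together have entropy $\int s(g)-tc(\alpha,\beta)$. It remains to use $\Ent(f)\ge\sum_xs(E\xi(x))$ and lower semicontinuity.\qquad$\Box$

\section{The Upper Bound}

We follow the entropy of marginals on boxes, in the manner of refs.~\citen{HS}, \citen{J} and \citen{V}.

\begin{lemma}\label{upper}
Let $\rho$ be a weak solution. Suppose that under a sequence of cheap controls $(\pi^N,J^N)\to(\rho,F(\rho))$ in probability. Then $\liminf N^{-d}\,\text{cost}\ge\JV(\rho)$.
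\end{lemma}
\pf We may again assume $f_t>0$. Since $(r-\rho)^2=F(\rho)-F(r)+F'(\rho)(r-\rho)$, the hypothesis and (\ref{current}) imply
\begin{equation}
\int_0^TE\Delta(\xi_t,\rho_t)\,dt\to0 .
\label{strong}
\end{equation}
Fix a test function $0\le\varphi\le1$ and small $h,\kappa>0$. Let $\rho^\kappa$ be $\rho$ truncated to $[\kappa,1-\kappa]$. Choose a continuous $r$ with values in that interval and $\|r-\rho^\kappa\|_{L^1}\le\kappa^3$, and put $\lambda=s'(r)$. Let $n=\lfloor hN\rfloor$ and $\Pi_a=a+\{0,\dots,n-1\}^d$, and let $g_a$ be the marginal of $f_t$ on $\Pi_a$.

Formula (\ref{dent}) holds for $g_a$, with $W=g_a(\xi^{x,x'})/g_a(\xi)$ and the sum restricted to pairs that meet $\Pi_a$. Put $\epsilon=1_{\Pi_a}(x)-1_{\Pi_a}(x')$ and evaluate $\lambda$ at $(t,x/N)$. By (\ref{young}),
\begin{equation}
b\log W\le\Psi(b|p)+p\,(We^{\epsilon\lambda}-1)-\epsilon\lambda b .
\label{split}
\end{equation}
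Multiply the resulting inequality for $\frac d{dt}\Ent(g_a)$ by $\varphi(t,a/N)\,n^{-d}N^{-d}$, sum over $a\in\T_N$, and integrate in time. Let $\varphi_h(t,x)$ be the average of $\varphi(t,\cdot)$ over $x-[0,h]^d$. By Lemma~\ref{regular}(i) and (\ref{strong}), the left side tends to $-\iint\partial_t\varphi_h\,s(\rho)$. On the right side there are four contributions.

{\em The terms $\Psi$.} Each pair has total weight at most $1+O(1/n)$, so these terms give at most $N^{-d}\,\text{cost}+o(1)$.

{\em The terms $-\epsilon\lambda b$.} We have
\[
Nn^{-d}\sum_a\varphi(t,a/N)\,\epsilon=-(x'-x)\cdot\nabla\varphi_h(t,x/N)+o(1).
\]
By (\ref{mart}), Lemma~\ref{regular}(iii) and (\ref{strong}), the contribution tends to $\iint\partial_1\varphi_h\,\lambda F(\rho)$.

{\em The middle term, for pairs inside $\Pi_a$.} Here $E[\xi(x)(1-\xi(x'))(W-1)]=E[\xi(x')-\xi(x)]$. After summation by parts the contribution tends to $-\iint\partial_1\varphi_h\,\rho$.

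{\em The middle term, for pairs that cross the boundary.} Let $\bar x$ be the end that lies in $\Pi_a$. Let $g^0,g^1$ be the values of $g_a$ with $\bar x$ empty and occupied, as functions of the other coordinates. The expectation of $\xi(x)(1-\xi(x'))(We^{\epsilon\lambda}-1)$ is at most $\sum(g^0e^\lambda-g^1)^+$ for an outgoing pair, and at most $\sum(g^1e^{-\lambda}-g^0)^+$ for an incoming pair. With $\rho$ standing for $\rho_t^N(\bar x)$, both sums are at most
\[
\kappa^{-1}\delta+2\kappa+\kappa^{-2}|r-\rho^\kappa|+o(1),\qquad\text{where }\ \delta=\sum|\rho g^0-(1-\rho)g^1| .
\]
To estimate $\delta$, take a block outside $\Pi_a$ within distance $C\ell$ of $\bar x$. Exchanging $\bar x$ with a site of this block changes $f_t$ by at most $C\ell\,\D_{\bar x}^{1/2}$ in $\ell^1$, where $\D_{\bar x}$ is the part of $\D(f_t)$ carried by bonds within distance $C\ell$ of $\bar x$. Sum out the coordinates outside $\Pi_a$ and average over the sites of the block. This gives
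\[
\delta\le C\ell\,\D_{\bar x}^{1/2}+E|\xi^\ell(\text{block})-\rho| .
\]
The average of the right side over $\bar x$ and $t$ tends to $0$, by Lemma~\ref{regular} and (\ref{strong}). A given pair crosses the boundary of $O(n^{d-1})$ boxes, so the contribution is at most $C\kappa/h+o(1)$.

Let $N\to\infty$ and then $\kappa\to0$. Since $q=Fs'-r$, we obtain $\mu_\rho(\varphi_h)\le\liminf N^{-d}\,\text{cost}$. Finally let $h\to0$.\qquad$\Box$

\section{The Lower Bound}

We first use reflection to produce a single anti-shock.

\begin{lemma}\label{reflect}
Let $\alpha>\beta$ and $\tau<\tau_0$. Let $w_t$ be the anti-shock $(\alpha,\beta)$ that starts on $\{x_1=a\}$, and let $\Pi=\{|x_1-a|\le\frac18\}$. There is a control on $[0,\tau]$ with the following properties. It is invariant under lattice translations in $y$, and its cost is at most $N^d(\tau c(\alpha,\beta)+o(1))$. Its process $\zeta$ satisfies $E\Delta_\Pi(\zeta_{t_N},w_t)\to0$ whenever $t_N\to t$. On $\Pi$, $\zeta_0$ can be coupled with a sample of $\nu_{w_0}$ with $o(N^d)$ expected discrepancies.
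\end{lemma}
\pf Let $R\xi(x)=\xi(-x)$, and let $L^*$ be the adjoint of $L$ for the uniform measure. It is the generator associated with $p(-\cdot)$. As observed in ref.~\citen{L},
\begin{equation}
RL=L^*R .
\label{commutation}
\end{equation}
Hence the law $\PP_u$ of the process started from the uniform measure is invariant under the map $(\xi_t)_{t\le\sigma}\mapsto(R\xi_{\sigma-t})_{t\le\sigma}$, with right-continuous versions understood.

Take the process $\xi$ of Lemma~\ref{two}(ii) and regular times $\sigma=\sigma_N\ge\tau$ with $\sigma_N\to\tau$. Set $\zeta_t=R\xi_{\sigma-t}$. By the invariance just noted, the laws of $\zeta$ and of $\xi$ have the same entropy relative to $\PP_u$, namely $\Ent(\nu_g)+N^d\log2$. The initial law of $\zeta$ accounts for $\Ent(f_\sigma)+N^d\log2$ of it. By the chain rule and Lemma~\ref{two}, the conditional relative entropy of the path given $\zeta_0$ is
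\[
\Ent(\nu_g)-\Ent(f_\sigma)\le N^d\big(\tau c(\alpha,\beta)+o(1)\big).
\]
Sampling the clocks from $P$ conditioned on the path gives a control with this cost.

The map turns the shock $(\beta,\alpha)$ into the anti-shock $(\alpha,\beta)$, with the same speed. After a translation, the remaining claims follow from Lemma~\ref{two}(ii) and Lemma~\ref{regular}(ii).\qquad$\Box$

Shocks must be run forwards and anti-shocks backwards, at the same time. We join the two along a layer in which the control spends little.

\begin{lemma}\label{step}
Let $w$ be polygonal and let $M\ge1$ be an integer. Let $\tau$ be small, with $T/\tau$ an integer. For each step $[t,t+\tau]$, $t\in\tau\Z$, there is a control on $[0,\tau]$ under which $\xi_0$ has law $\nu_{w(t)}$, whose cost is at most $N^d(\mu_w^+([t,t+\tau]\times\T)+o(1))$, and such that
\[
\limsup E\Delta(\xi_{t_N},w(t+t'))\le e_t\qquad\text{whenever }t_N\to t'\in[0,\tau].
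\]
Here $\sum_te_t\le C(M^{-1/2}+M^2\tau)$, and $C$ depends only on $w$, $p$ and $T$.
\end{lemma}
\pf Put $D=10V_0\tau$ and $R_0=(M+2)D$. Call a step {\em exceptional} if a front begins or ends during it, or if two fronts of the same lane are within $4R_0$ of each other at time $t$. There are at most $CM$ such steps. In them we use typical clocks. Comparing with stationary processes by Lemma~\ref{local}, away from the discontinuities of $w(t)$, gives $e_t\le C\tau$.

In any other step, consider an anti-shock $(\alpha,\beta)$ at position $a$ in the lane $B$. Take the process $\zeta$ of Lemma~\ref{reflect}, with $\zeta_0$ coupled to $\xi_0$ on $\{|x_1-a|<R_0\}\times B$, and with its clocks drawn given $\zeta_0$. Do this for all anti-shocks, conditionally independently given $\xi_0$.

By translation invariance and superadditivity, the clocks of $\zeta$ within the lane cost at most $N^d(\tau c(\alpha,\beta)|B|+o(1))$. (We discard one layer of sites if needed, so that disjoint translates of the lane fit on the lattice.) By superadditivity again there is $k\in\{1,\dots,M\}$ such that the clocks in
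\[
S=\{kD<|x_1-a|<(k+1)D\}\times B
\]
cost at most $N^d(\tau c(\alpha,\beta)/M+o(1))$. Along each of the finitely many subsequences defined by these indices we may regard $k$ as fixed.

Call $\{|x_1-a|<(k+\frac12)D\}\times B$ the {\em core} of the anti-shock. The cores are disjoint. Drive $\xi$ by the clocks of $\zeta$ within each core, and by typical clocks elsewhere. This control has the stated cost.

Discard the points that are within $R_0$ of a lane boundary and are also, either within $2R_0$ in the coordinate $x_1$ of a front of some lane, or within $R_0$ of a lane boundary of another direction. They have volume at most $CM^2\tau^2$. Let $U$ be the ball of radius $2V_0\tau$ about any other point. We compare $\xi$ on $U$, by Lemma~\ref{local}, with one of the following processes.
\begin{itemize}
\item[(a)] If $U$ meets a lane boundary, the clocks there are typical. Use a process as in Lemma~\ref{two}(i), or a stationary one.
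\item[(b)] If $U$ lies in one lane and meets no core, the clocks are again typical. Use Lemma~\ref{two}(ii) if there is a shock within distance $R_0$, and a stationary process otherwise.
\item[(c)] If $U$ lies in a core, use $\zeta$.
\item[(d)] Otherwise $U$ lies in a component $S'$ of some $S$, on which $w$ is constant, say equal to $\alpha$. Use a process $\xi'$ with initial law $\nu_\alpha$ that has the initial values and the clocks of $\xi$ in $S'$, and typical clocks elsewhere.
\end{itemize}
In the first three cases the error on the concentric ball of radius $V_0\tau$ is $o(1)$, and finitely many of these balls suffice. In case (d) the law of $\xi'$ has entropy at most $N^d(C\tau/M+o(1))$ relative to the stationary process of density $\alpha$. The same is then true of its marginal at any time. The set $S'$ has at most $C\tau N^d$ sites, so Marton's inequality gives
\[
E\Delta_{S'}(\xi'_{t_N},\alpha)\le C\tau M^{-1/2}+o(1).
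\]
Thus $e_t\le C(\tau M^{-1/2}+M^2\tau^2)$ in these steps.\qquad$\Box$

\noindent{\bf Proof} (of Theorem~\ref{exact}): For the upper bound we may suppose that the limit involving $\limsup$ is finite. Choose $N_k\to\infty$ and $\delta_k\to0$ along which it is attained, and let $Q=\PP(\cdot\,|A_{\delta_k})$. Then $-\log\PP(A_{\delta_k})=H(Q|\PP)$, which is the sum of $H(f_0|\nu_{\rho_*})$ and of the cost. By (\ref{current}) and (\ref{mass}) the initial empirical measure converges to $\rho_0$ in probability. The variational formula for relative entropy then gives $\liminf N^{-d}H(f_0|\nu_{\rho_*})\ge I_0(\rho_0)$. Lemma~\ref{upper} bounds the cost.

For the lower bound we may suppose that $\JV(\rho)<\infty$ and, by Lemma~\ref{dense}, that $\rho=w$ is polygonal. Start from $\nu_{w(0)}$ and use the controls of Lemma~\ref{step} in succession, as follows. Stop the step $[t,t+\tau]$ at a regular time $t_N\le\tau$ with $t_N\to\tau$. By Lemma~\ref{regular}(ii), couple the configuration reached with a sample of $\nu_{w(t+\tau)}$, with at most $N^d(e_t+o(1))$ expected discrepancies. Draw the clocks of the next step given this sample. Use typical clocks for the time $o(1)$ left at the end.

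Let $Q$ be the joint law of the first configuration and of the concatenated clocks. By the chain rule and convexity,
\[
H(Q|\PP)\le N^d\big(I_0(w(0))+\JV(w)+o(1)\big).
\]
Under $Q$ the process itself is never restarted. Since discrepancies do not increase under common clocks, it differs from the restarted process at no more than $N^d(\sum e_t+o(1))$ sites on average. By Lemma~\ref{step} and (\ref{current}),
\[
\limsup E\big(\|\pi^N-w\|+\|J^N-F(w)\|\big)\le C(M^{-1/2}+M^2\tau).
\]
Taking $M$ large and then $\tau$ small brings $\liminf Q(A_\delta)$ as close to $1$ as we wish. The entropy inequality $Q(A_\delta)\log(1/\PP(A_\delta))\le H(Q|\PP)+\log2$ concludes the proof.\qquad$\Box$

\section{Deviations Off the Weak Solutions}

Every profile that depends only on $y$ is a stationary weak solution with $\JV=0$. Thin alternating full and empty lanes therefore approximate, at bounded cost, the pair with density $\frac12$ and current $0$. So $I$ is not lower semicontinuous. To rule out its envelope as well, we show that weak solutions of bounded cost have an almost constant total current over long times, while the particle system need not.

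\begin{lemma}\label{variance}
For a weak solution $\rho$ let $\Var(t,y)$ be the variance of $\rho(t,\cdot,y)$ on the circle. Then $\iint\Var(t,y)^2\,dt\,dy\le2\JV(\rho)+3$.
\end{lemma}
\pf By (\ref{slice}) we may work on the circle, with $\JV<\infty$. Let $\bar\rho$ be the total mass, and let $\psi$ be $u-\bar\rho x$ minus its spatial mean. This function is periodic and $|\psi|\le1$. Let $\chi(t)$ be a cutoff that increases from $0$ to $1$ and then decreases to $0$. If $\nu_t$ is the distribution of $\rho(t,\cdot)$, then
\[
\mu_\rho(\chi\psi)=\int\chi\,\Gamma(\nu_t)\,dt-\iint\chi'\psi\,s(\rho).
\]
The last term is at most $2\log2$ in absolute value. Also
\[
|\mu_\rho(\chi\psi)|\le2\mu_\rho^+(\chi)-\mu_\rho(\chi)\le2\JV+2\log2 .
\]
Now use (\ref{gamma}).\qquad$\Box$

\noindent{\bf Proof} (of Theorem~\ref{fails}): Let $W=N/\lfloor\sqrt{N/T}\rfloor$, so that $W^2\sim TN$, and let $\phi(x)=\cos(2\pi x_2/W)$. Start from $\xi_0=1_{\{\phi\ge0\}}$ and use typical clocks. Under $\nu_{\rho_*}$ this configuration has probability at least $\min(\rho_*,1-\rho_*)^{N^d}$. It therefore suffices to show that, from this start, $J^N(G)\ge2c_0$ with probability bounded away from zero.

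Write $\langle\cdot\rangle$ for the average over sites, and put
\[
m_t(x)=E\xi_t(x),\qquad a(t)=\big\langle Q(\xi_t(x)\ne\xi_t(x+e_2))\big\rangle .
\]
The constants below do not depend on $T$. By Lemma~\ref{regular},
\begin{equation}
\int_0^TN^{-d}\D(f_t)\,dt\le C/N .
\label{dirichlet}
\end{equation}
Because $\sum z_2p(z)=0$, the transversal current $\sum_zz_2p(z)\xi(x)(1-\xi(x+z))$ is a linear combination of terms $\xi(x)(\xi(x+z)-\xi(x+z'))$ with $z,z'\ne0$. Such a term changes sign under the exchange of $x+z$ and $x+z'$. Its mean is therefore bounded by a constant times the square root of the Dirichlet form near $x$. It follows that
\[
\Big|\frac d{dt}\langle\phi\,m_t\rangle\Big|\le\frac{CN}W\big(N^{-d}\D(f_t)\big)^{1/2}+\frac{CN}{W^2}.
\]
By (\ref{dirichlet}), for $t\le\theta T$ and $\theta\le1$,
\begin{equation}
\big\langle|\phi|\,|m_t-\xi_0|\big\rangle=\langle\phi\,(\xi_0-m_t)\rangle\le C\sqrt\theta .
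\label{persist}
\end{equation}
We draw two conclusions from this.

First, treating separately the sites where $|\phi|\le\theta^{1/4}$, we get
\begin{equation}
a(t)\le2\langle|m_t-\xi_0|\rangle+o(1)\le C\theta^{1/4}+o(1)\qquad(t\le\theta T).
\label{early}
\end{equation}

Second, $\langle\phi\,\xi_0\rangle\to1/\pi$, so there is $\theta_0>0$ such that $\langle\phi\,m_t\rangle\ge\frac14$ for $t\le\theta_0T$ and large $N$. For these times, summation by parts and the Schwarz inequality give
\[
\frac1{CW}\le\big\langle|m_t(x+e_2)-m_t(x)|\big\rangle\le\big(2a(t)\,N^{-d}\D(f_t)\big)^{1/2}.
\]
Integrate over $[0,\theta_0T]$ and use (\ref{dirichlet}). For some $c_1>0$ we obtain
\begin{equation}
\liminf_{N\to\infty}\frac1T\int_0^Ta(t)\,dt\ge2c_1 .
\label{late}
\end{equation}

Choose $\theta$ with $C\theta^{1/4}\le c_1$ in (\ref{early}), and a smooth probability density $\zeta$ supported in $[0,\theta]$. Set $G(t)=T^{-1}(1-\zeta(t/T))$ and $c_0=c_1/8$. By (\ref{current}) and Lemma~\ref{regular}(iii), $EJ^N(G)=\frac12\int G\,a\,dt+o(1)$. By (\ref{early}) and (\ref{late}) this is at least $4c_0-o(1)$. On the other hand $F\le\frac14$, so (\ref{current}) shows that $J^N(G)\le\frac14$ up to an error that vanishes in $L^1$. Hence $\liminf Q(J^N(G)\ge2c_0)>0$.

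Finally let $\rho$ be a weak solution, and let $\bar\rho(y)$ be the conserved mass of the slice $\rho^y$. Then
\[
\int F(\rho_t)\,dx=\int F(\bar\rho(y))\,dy-\int\Var(t,y)\,dy .
\]
Since $\int G\,dt=0$, Lemma~\ref{variance} gives
\[
\Big|\iint GF(\rho)\Big|\le(1+\sup\zeta)\Big(\frac{2\JV(\rho)+3}T\Big)^{1/2}.
\]
Neither $\zeta$ nor $c_0$ depends on $T$. So for large $T$ the inequality $\iint GF(\rho)>c_0$ forces $\JV(\rho)\ge K$. The set of pairs whose current $J$ satisfies $J(G)>c_0$ is open. The lower semicontinuous envelope of $I$ is therefore also at least $K$ on it, and in particular on the closed set $\{J(G)\ge2c_0\}$. Taking $K>-\log\min(\rho_*,1-\rho_*)$ contradicts the upper bound.\qquad$\Box$

\begin{thebibliography}{99}

\bibitem{BBC} Barr\'e, J., Bernardin, C., Chetrite, R.: {\em Density Large Deviations for Multidimensional Stochastic Hyperbolic Conservation Laws.} J. Stat. Phys. {\bf 170} (2018), 466--491.

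\bibitem{BBMN} Bellettini, G., Bertini, L., Mariani, M., Novaga, M.: {\em $\Gamma$-Entropy Cost for Scalar Conservation Laws.} Arch. Ration. Mech. Anal. {\bf 195} (2010), 261--309.

\bibitem{BDGJL} Bertini, L., De Sole, A., Gabrielli, D., Jona-Lasinio, G., Landim, C.: {\em Macroscopic Fluctuation Theory for Stationary Non-Equilibrium States.} J. Stat. Phys. {\bf 107} (2002), 635--675.

\bibitem{CLM} Contreras Hip, A., Lamy, X., Marconi, E.: {\em Generalized Characteristics for Finite Entropy Solutions of Burgers' Equation.} Nonlinear Anal. {\bf 219} (2022).

\bibitem{CL} Crandall, M.G., Lions, P.-L.: {\em Viscosity Solutions of Hamilton--Jacobi Equations.} Trans. Amer. Math. Soc. {\bf 277} (1983), 1--42.

\bibitem{D} Dafermos, C.M.: {\em Polygonal Approximations of Solutions of the Initial Value Problem for a Conservation Law.} J. Math. Anal. Appl. {\bf 38} (1972), 33--41.

\bibitem{DDV} Das, S., Dauvergne, D., Vir\'ag, B.: {\em Upper Tail Large Deviations of the Directed Landscape.} Preprint (2024).

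\bibitem{DOW} De Lellis, C., Otto, F., Westdickenberg, M.: {\em Minimal Entropy Conditions for Burgers Equation.} Quart. Appl. Math. {\bf 62} (2004), 687--700.

\bibitem{HS} Holley, R., Stroock, D.: {\em In One and Two Dimensions, Every Stationary Measure for a Stochastic Ising Model is a Gibbs State.} Commun. Math. Phys. {\bf 55} (1977), 37--45.

\bibitem{J} Jensen, L.: {\em Large Deviations of the Asymmetric Simple Exclusion Process in One Dimension.} Ph.D. Thesis, New York University (2000).

\bibitem{KL} Kipnis, C., Landim, C.: {\em Scaling Limits of Interacting Particle Systems.} Springer (1999).

\bibitem{K} Kosygina, E.: {\em The Behavior of the Specific Entropy in the Hydrodynamic Scaling Limit.} Ann. Probab. {\bf 29} (2001), 1086--1110.

\bibitem{L} Loulakis, M.: {\em On the Symmetry of the Diffusion Coefficient in Asymmetric Simple Exclusion.} J. Stat. Phys. {\bf 119} (2005), 853--860.

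\bibitem{Ma} Mariani, M.: {\em Large Deviations Principles for Stochastic Scalar Conservation Laws.} Probab. Th. Rel. Fields {\bf 147} (2010), 607--648.

\bibitem{M} Marton, K.: {\em A Simple Proof of the Blowing-Up Lemma.} IEEE Trans. Inform. Theory {\bf 32} (1986), 445--446.

\bibitem{P} Panov, E.Yu.: {\em Uniqueness of the Solution of the Cauchy Problem for a First Order Quasilinear Equation with One Admissible Strictly Convex Entropy.} Math. Notes {\bf 55} (1994), 517--525.

\bibitem{QT} Quastel, J., Tsai, L.-C.: {\em Hydrodynamic Large Deviations of TASEP.} arXiv:2104.04444.

\bibitem{R} Rezakhanlou, F.: {\em Hydrodynamic Limit for Attractive Particle Systems on $\Z^d$.} Commun. Math. Phys. {\bf 140} (1991), 417--448.

\bibitem{SV} Sethuraman, S., Varadhan, S.R.S.: {\em Atypical Behaviors of a Tagged Particle in Asymmetric Simple Exclusion.} arXiv:2311.07800.

\bibitem{T} Tartar, L.: {\em Compensated Compactness and Applications to Partial Differential Equations.} Heriot--Watt Symposium IV, Pitman (1979), 136--212.

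\bibitem{V} Varadhan, S.R.S.: {\em Large Deviations for the Asymmetric Simple Exclusion Process.} Adv. Stud. Pure Math. {\bf 39} (2004), 1--27.

\bibitem{Vi} Vilensky, Y.: {\em Large Deviation Bounds for the Totally Asymmetric Simple Exclusion Process.} Ph.D. Thesis, New York University (2008).

\end{thebibliography}
\end{document}
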